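# Products of four harmonic functions and the semilinear Calderón problem for Lipschitz metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that products of four harmonic functions span a dense subspace of $L^s$, $1\le s<\infty$, on every compact connected Riemannian manifold with boundary of dimension at least three. The metric need only be Lipschitz, and the boundary values may be supported in any boundary patch. We also show that local boundary measurements for $-\Delta_gu+q|u|^{p-1}u=0$ determine the manifold, its Lipschitz metric and $q>0$, for every $p>1$ other than $3,5,7$. This uniqueness fails for Hölder metrics.

## 1. Introduction

Throughout, $M$ is a compact connected smooth manifold of dimension $n\ge3$ with nonempty boundary, $g$ is a **Lipschitz** Riemannian metric, and $\Gamma\subset\partial M$ is nonempty and open. We write $u^f$ for the harmonic extension of $f\in C(\partial M)$.

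For the superlinear nonlinearities below and small $f\in C_c^\infty(\Gamma)$, the problem
$$-\Delta_gu+\mathcal N(x,u)=0,\qquad u|_{\partial M}=f,$$
has a unique small solution, by contraction in $C(M)$. The local Dirichlet-to-Neumann map $f\mapsto\partial_\nu u\,dS|_\Gamma$ has the weak form
$$\langle\Lambda f,f'\rangle=\langle\Lambda^0f,f'\rangle+\int_M\mathcal N(x,u)u^{f'}dV,\qquad \langle\Lambda^0f,f'\rangle=\int_M\langle\nabla u^f,\nabla u^{f'}\rangle\,dV, \tag{1}$$
for $f'\in C_c^\infty(\Gamma)$. Higher order linearization [KLU, FO, LLLS] reduces the recovery of $\mathcal N$ to the completeness of products of harmonic functions.

### Previous results

Completeness has been known only under structural hypotheses on the metric.

- Products of two are complete on Euclidean domains, even with local data [DKSU], and on certain Kähler manifolds [GST, LS].
- Products of four are complete on transversally anisotropic manifolds [LLLS]. See [FO, LS] for conformally transversally anisotropic manifolds.
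- Busch, Liimatainen and Uhlmann [BLU] recently proved completeness of products of two, with local data, on real-analytic manifolds.

A solution of the linear anisotropic Calderón problem for $C^\infty$ metrics was announced by OpenAI in 2026. I rely on the account in [BLU], which notes that the method does not appear to give density of products. Chen, Jiang, Liu and Tao [CJLT] determine smooth real potentials on a given smooth manifold. Neither result is used here.

For fractional power nonlinearities, [LLST] recovers an unknown smooth surface up to conformal gauge. In dimension $n\ge3$ it recovers $q$ on a known transversally anisotropic manifold. I know of no result recovering a general Lipschitz metric in dimension $n\ge3$ from linear or semilinear boundary data.

### New results

**Theorem 1.** The products $u^{f_1}u^{f_2}u^{f_3}u^{f_4}$, with $f_j\in C_c^\infty(\Gamma)$, span a dense subspace of $L^s(M)$ for every $1\le s<\infty$.

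There is no geometric hypothesis. To my knowledge the theorem is new even for $C^\infty$ metrics and $\Gamma=\partial M$.

**Corollary 2.** Let $(M,g)$ be known, and let $\mathcal N(x,t)=\sum_{k\ge3}q_k(x)t^k$ converge in $L^\infty(M;\mathbb C)$ for small $|t|$. Then $\Lambda$ determines every $q_k$.

**Theorem 3.** Let $(M_i,g_i)$, $i=1,2$, be $n$-dimensional manifolds as above, with a common boundary patch $\Gamma$. Let $q_i\in L^\infty(M_i)$ be positive almost everywhere. Suppose that either

- $\mathcal N(t)=|t|^{p-1}t$ with $p\in(1,\infty)\setminus\{3,5,7\}$, or
- $\mathcal N(t)=t^p$ with an integer $p\ge8$.

If the local Dirichlet-to-Neumann maps of $-\Delta_{g_i}u+q_i\mathcal N(u)=0$ agree on small real data, then there is an isometry $\Phi:M_1\to M_2$ with $\Phi|_\Gamma=\mathrm{id}$ and $q_1=q_2\circ\Phi$ almost everywhere. In the interior, $\Phi$ is a diffeomorphism of class $W^{2,t}_{\rm loc}$ for all $t<\infty$.

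Section 7 shows that Theorem 3 fails for metrics that are Hölder continuous of every order less than one. I do not treat products of two or three functions, or the excluded exponents when the metric is unknown.

### Method

The starting point is the idea in Bhattacharyya, Krupchyk, Sahoo and Uhlmann [BKSU]. Linearization supplies more than two solutions, so their complex phases need only cancel collectively, and this removes an obstruction present for pairs. In [BKSU] the obstruction is a gauge. Here it is the need for a limiting Carleman weight.

We place the real parts of four phases at the vertices of a tetrahedron. Each weight can then be strictly pseudoconvex, a condition stable under perturbation of the metric, while the sum of the four has a strict maximum.

We also use inversion in an exterior ball as in [DKSU], Burq's pairs of weights [B], and averaging over phases in the spirit of Haberman and Tataru [HT]. Theorem 3 uses the Plotkin–Rudin equimeasurability argument [R] and the Poisson embedding [LLS].

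## 2. Preliminaries

We use the standard theory of elliptic equations with Lipschitz leading coefficients [GT]: interior and boundary $W^{2,t}$ regularity, the maximum principle, Harnack's inequality and Green functions. We also use unique continuation [AKS]: a harmonic function on a connected open set is zero if it vanishes on an open subset, or has zero Cauchy data on an open piece of a smooth boundary.

Push $\partial M$ outward over a small disc in $\Gamma$, centred at any chosen point, and extend $g$ as a Lipschitz metric. This gives a compact connected manifold $\widetilde M\supset M$ whose interior contains the chosen point, and a nonempty connected open set $\mathcal O=\widetilde M^\circ\setminus M$. Let $G$ denote the Dirichlet Green operator of $-\Delta_g$ on $\widetilde M$, and also its kernel.

For $\sigma\in C_c^\infty(\mathcal O)$ we have $G\sigma|_M=u^f$ with $f\in C_c(\Gamma)$. By the maximum principle, this is a uniform limit of harmonic functions with data in $C_c^\infty(\Gamma)$.

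## 3. Four weights

Fix a unit vector $z_*\in\mathbb R^n$ and put $\varrho=|z-z_*|$. For a number $\rho\in(0,1/10)$ chosen below, let
$$A=\{\rho<\varrho<4\},\qquad A'=\{2\rho\le\varrho\le3\}.$$

Call a real function $\psi$ *admissible* at $z$ if $\operatorname{tr}(\psi''(z)|_\Pi)>0$ for every two-dimensional subspace $\Pi$ containing $\nabla\psi(z)$. On compact sets this is an open condition in $C^2$. Where $\nabla\psi\ne0$, it is Hörmander's condition for the Laplacian.

Let $R_1,\dots,R_4$ be the diagonal $3\times3$ matrices with entries $\pm1$ and determinant one. In $\mathbb C^3\subset\mathbb C^n$ put
$$\zeta_j^0=R_j\Big(\tfrac{(1,1,1)}{\sqrt3}+i\tfrac{(1,-1,0)}{\sqrt2}\Big),\qquad\alpha_j^0=\operatorname{Re}\zeta_j^0.$$
The $\zeta_j^0$ are pairwise linearly independent, satisfy $\zeta_j^0\cdot\zeta_j^0=0$, and sum to zero. Set
$$\kappa=10^{-3},\qquad Q_\alpha(z)=\frac52\frac{(\alpha\cdot z)^2}{|\alpha|^2}-|z|^2.$$
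Since $\sum_j(\alpha_j^0\cdot z)^2=\frac43(z_1^2+z_2^2+z_3^2)$,
$$\sum_jQ_{\alpha_j^0}(z)\le-\tfrac23|z|^2. \tag{2}$$

**Lemma 4.** There are $\rho$ and functions $\omega_j^\pm\in C^\infty(\mathbb R^n\setminus\{z_*\})$, vanishing for $\varrho\ge1/2$, such that
$$\psi^\pm_{j,\alpha}=\alpha\cdot z+\kappa Q_\alpha+\omega_j^\pm,\qquad\psi_{j,\alpha}=\max(\psi_{j,\alpha}^+,\psi_{j,\alpha}^-)$$
have the following properties for $\alpha$ and $\alpha_j$ near $\alpha_j^0$.

(a) Both $\psi_{j,\alpha}^\pm$ are admissible on $\overline A$. At every critical point of either one, the other is strictly larger.

(b) $\psi_{j,\alpha}\le6$ on $\overline A$, and $\psi_{j,\alpha}\le-20$ on $\{\rho\le\varrho\le3\rho\}$.

(c) If $\sum_j\alpha_j=0$, then $\sum_j\psi_{j,\alpha_j}\le-\frac\kappa2|z|^2$ on $\overline A$.

*Proof.* First take $\alpha=\alpha_j^0$. Let $0\le\chi\le1$ be smooth, equal to one on $[0,1/4]$ and zero on $[1/3,\infty)$. For small $\eta>0$ put
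$$\omega=\eta\chi(\varrho)(\log\varrho+\varrho)\le0,\qquad\psi^0=\alpha\cdot z+\kappa Q_\alpha+\omega.$$
If $P_\Pi$ is the orthogonal projection onto a plane $\Pi$, then
$$\operatorname{tr}(Q_\alpha''|_\Pi)=5|P_\Pi\alpha|^2-4,\qquad\operatorname{tr}\big((\log\varrho+\varrho)''|_\Pi\big)\ge1/\varrho.$$
On $\{\varrho\le4\}$ we have $\kappa|\nabla Q_\alpha|\le1/8$. Let $\Pi\ni\nabla\psi^0$, and consider two cases.

- If $|\nabla\omega|\le1/8$, then $|P_\Pi\alpha|^2\ge15/16$. Thus $\kappa Q_\alpha$ contributes at least $\kappa/2$ to the trace, and $\omega$ contributes at least $-C\eta$.
- If $|\nabla\omega|>1/8$ and $\eta$ is small, then $\varrho<1/4$ and $\eta/\varrho>1/16$. The trace is at least $1/16-4\kappa>0$.

Hence $\psi^0$ is admissible on $\{0<\varrho\le4\}$ for a fixed small $\eta$. Its critical points there lie in a compact subset of $\{0<\varrho<1/4\}$. By Sard's theorem, adding a small cut-off linear function makes them nondegenerate, hence finite in number. Call them $z^{(k)}$, and keep the name $\psi^0$.

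By admissibility, the Hessian at $z^{(k)}$ has a unit eigenvector $e_k$ with eigenvalue $h_k>0$. Choose $\ell\in C_c^\infty(\{0<\varrho<1/4\})$ equal to $e_k\cdot(z-z^{(k)})$ near each $z^{(k)}$. For small $\tau>0$, the critical points of $\psi^\pm=\psi^0\pm\tau\ell$ are $z^{(k)}\mp\tau e_k/h_k+O(\tau^2)$. At these points $\pm\ell<0$, which proves (a).

The perturbations are arbitrarily small and supported in $|z|\ge3/4$, so (c) follows from (2). Finally choose $\rho$ small enough for (b), using $\omega\to-\infty$ at $z_*$. All the inequalities have room to spare, so they persist for nearby $\alpha$. ∎

We consider operators on $A$ of the form
$$L=\varrho^{2n-4}\operatorname{div}(\varrho^{4-2n}a\nabla),\qquad a(0)=I,\qquad\|a-I\|_{W^{1,\infty}(A)}\le\varepsilon, \tag{3}$$
with $a$ real symmetric. Thus $L=a^{kl}\partial_k\partial_l+b\cdot\nabla$ with $b$ bounded.

Until the end of Section 4, $\varepsilon$ is small, $\lambda$ is large, and constants are independent of $L,\varepsilon,\lambda,\alpha$. We fix $j$ and write $\psi=\psi_{j,\alpha}$. For $F\in L^\infty(A)$ put
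$$m(F)=\lambda^{-3/2}\|e^{-\lambda\psi}F\|_2,\qquad m_\infty(F)=\lambda^{-3/2}\|e^{-\lambda\psi}F\|_\infty.$$

**Lemma 5.** There is a linear operator $S_\alpha$, continuous in $\alpha$, such that $r=S_\alpha F$ solves $Lr=F$ in $A$ and
$$\|e^{-\lambda\psi}\nabla^kr\|_{L^2(A')}\le C\lambda^km(F),\qquad k=0,1,2. \tag{4}$$
Moreover, at every $z\in A'$,
$$e^{-\lambda\psi}(|r|+\lambda^{-1}|\nabla r|)\le C\big(\lambda^{n/2}m(F)+m_\infty(F)\big), \tag{5}$$
$$e^{-\lambda\psi}|\nabla r|\le C\lambda\Big(\sup_{B(z,1/\lambda)}e^{-\lambda\psi}|r|+m_\infty(F)\Big). \tag{6}$$

*Proof.* Write $[w]_\phi=\sum_{k=0}^2\lambda^{3/2-k}\|e^{\lambda\phi}\nabla^kw\|_2$. Let $\phi=\psi^\pm$, and let $w\in C_c^\infty(A)$ vanish on a fixed neighbourhood of the critical points of $\phi$. Hörmander's Carleman estimate [H, Theorem 8.3.1] gives
$$[w]_\phi\le C\|e^{\lambda\phi}a_0^{kl}\partial_k\partial_lw\|_2$$
for constant symmetric $a_0$ near $I$. It is uniform in $a_0$ and $\alpha$, since admissibility holds with a uniform margin.

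Apply this on a partition of unity at scale $R\lambda^{-1/2}$, freezing $a$ on each piece. The total error is at most $C(\varepsilon R+R^{-1}+\lambda^{-1/2})[w]_\phi$. Taking $R$ large and then $\varepsilon$ small gives $[w]_\phi\le C\|e^{\lambda\phi}Lw\|_2$.

By Lemma 4(a), there are $c>0$ and cutoffs $\theta^\pm$ vanishing near the critical points of $\psi^\pm$ such that $\psi^\pm\le\psi-c$ on $\operatorname{supp}(1-\theta^\pm)$. For any $w\in C_c^\infty(A)$,
$$[w]_\psi\le[\theta^+w]_{\psi^+}+[\theta^-w]_{\psi^-}\le C\|e^{\lambda\psi}Lw\|_2+Ce^{-c\lambda}[w]_\psi.$$
The last term is absorbed.

Since $L$ is symmetric for $\varrho^{4-2n}dz$, duality gives a solution of $Lr=F$ with $\|e^{-\lambda\psi}r\|_2\le Cm(F)$. Let $S_\alpha F$ be the solution minimizing this norm. It is linear in $F$, and continuous in $\alpha$ because the inner product is. Estimates (4)–(6) are the interior elliptic estimates on balls of radius $1/\lambda$, on which $e^{\lambda\psi}$ varies by a bounded factor. ∎

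## 4. Concentrating products

Let $\Sigma_\alpha=\{\beta\in\mathbb R^n:\beta\perp\alpha,\ |\beta|=|\alpha|\}$, a sphere of dimension $n-2$. For $\zeta=\alpha+i\beta$ with $\beta\in\Sigma_\alpha$, let $z_\perp$ be the component of $z$ orthogonal to $\alpha$ and $\beta$. Define
$$B_\zeta(z)=\frac{5\kappa}4\Big(\frac{(\zeta\cdot z)^2}{|\alpha|^2}-|z_\perp|^2\Big),\qquad U_\zeta=e^{\lambda(\zeta\cdot z+B_\zeta)}.$$
Then $\zeta\cdot\zeta=\zeta\cdot\nabla B_\zeta=0$, and
$$\operatorname{Re}B_\zeta=\kappa Q_\alpha-\tfrac\kappa4|z|^2,\qquad\Delta U_\zeta=(\lambda^2\nabla B_\zeta\cdot\nabla B_\zeta+\lambda\Delta B_\zeta)U_\zeta. \tag{7}$$

Note that $\psi=\alpha\cdot z+\kappa Q_\alpha$ on $\{|z|\le1/2\}\subset A'$. Fix $\chi_0\in C_c^\infty(\{|z|<1/3\})$ equal to one for $|z|\le1/4$, and put
$$F_\zeta=-L(\chi_0U_\zeta),\qquad u_\zeta=\chi_0U_\zeta+S_\alpha F_\zeta,\qquad\delta=\varepsilon+\lambda^{-1/2}.$$
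Then $Lu_\zeta=0$ in $A$.

By (7) and $|a-I|\le C\varepsilon|z|$, the function $e^{-\lambda\psi}F_\zeta$ is a cutoff error $O(e^{-c\lambda})$ plus a bounded number of terms
$$\delta\lambda^{3/2}h(z)\,e^{i\lambda\beta\cdot z}\Theta_\zeta(\sqrt\lambda z).$$
Here $|h|\le C$, $h$ is independent of $\zeta$, and $\Theta_\zeta$ lies in a fixed bounded subset of Schwartz space. Hence
$$m(F_\zeta)\le C\delta\lambda^{-n/4},\qquad m_\infty(F_\zeta)\le C\delta. \tag{8}$$
With (5), this gives
$$|u_\zeta|+|\nabla u_\zeta|\le C\lambda^ne^{\lambda\psi}\quad\text{on }A'. \tag{9}$$

For fixed $\alpha$, the functions $e^{i\lambda\beta\cdot z}\Theta_\zeta(\sqrt\lambda z)$ have inner products bounded by $C\lambda^{-n/2}(1+\sqrt\lambda|\beta-\beta'|)^{-n}$. The integral of this bound over $\beta'\in\Sigma_\alpha$ is $O(\lambda^{1-n})$. By Schur's test, if $\|k\|_{L^2(\Sigma_\alpha)}\le1$ and $F_k=\int k(\beta)F_{\alpha+i\beta}\,d\beta$, then
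$$m(F_k)\le C\delta\lambda^{-(n-1)/2},\qquad m_\infty(F_k)\le C\delta. \tag{10}$$

An $L^2$ bound on the remainders does not control a product of four of them. The next lemma gives the missing integrability after averaging in $\beta$. Put
$$\varphi=\psi+\tfrac\kappa{16}|z|^2,\qquad v[F]=\chi_0e^{-\lambda\varphi}S_\alpha F.$$

**Lemma 6.** For $2\le t<\infty$,
$$\Big\|\Big(\int_{\Sigma_\alpha}|v[F_{\alpha+i\beta}]|^2d\beta\Big)^{1/2}\Big\|_{L^t(\mathbb R^n)}\le C_t\,\delta\lambda^{-n/(2t)}.$$

*Proof.* **Frequency localization.** Let $r=S_\alpha F$, $v=v[F]$ and $P=e^{-\lambda\alpha\cdot z}\Delta e^{\lambda\alpha\cdot z}$. On the support of $\chi_0$, the function $\varphi-\alpha\cdot z$ is a quadratic form. So there
$$|Pv|\le Ce^{-\lambda\varphi}\big(|F|+|z||\nabla^2r|+(1+\lambda|z|)|\nabla r|+(\lambda+\lambda^2|z|^2)|r|\big).$$
Since $|z|^le^{-\lambda\varphi}\le C\lambda^{-l/2}e^{-\lambda\psi}$, (4) gives $\|Pv\|_2\le C\lambda^{3/2}m(F)$.

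The symbol of $P$ is $\lambda^2|\alpha|^2-|\xi|^2+2i\lambda\alpha\cdot\xi$. Its modulus is at least $c\lambda\operatorname{dist}(\xi,\lambda\Sigma_\alpha)$. Therefore
$$\|W\widehat v\|_2\le Cm(F),\qquad W(\xi)=1+\lambda^{-1/2}\operatorname{dist}(\xi,\lambda\Sigma_\alpha).$$

Fix $\theta\in C_c^\infty(\mathbb R^n)$ equal to one on the unit ball, and a large constant $R$ chosen below. For $N=1,2,4,\dots$ define $v^N=v^N[F]$ by
$$\widehat{v^N}=\mathbf 1_{\{N\le W<2N\}}\,\theta\big(\xi/(R\lambda)\big)\,\widehat v.$$
Only $O(\log\lambda)$ of these are nonzero. Put $v^\infty=v-\sum_Nv^N$.

The sphere $\Sigma_\alpha$ has codimension two, so the support of $\widehat{v^N}$ has measure at most $C_RN^2\lambda^{n-1}$. Plancherel and Cauchy–Schwarz give
$$\|v^N\|_2\le\frac{Cm(F)}N,\qquad\|v^N\|_\infty\le C_R\lambda^{(n-1)/2}m(F),\qquad\|v^\infty\|_2\le\frac{Cm(F)}{\sqrt\lambda}. \tag{11}$$

**Pointwise bounds.** Take $F=F_k$. By (10) and (11), $\|v^N\|_\infty\le C_R\delta$.

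On $1/4\le|z|\le1/2$, (5) and the Gaussian factor in $e^{-\lambda\varphi}$ give $e^{-\lambda\varphi}|r|\le C\delta$. Hence (6) yields $\|\nabla v\|_\infty\le C\lambda(\|v\|_\infty+\delta)$, with $C$ independent of $R$. Fix $R$ so large that
$$\|v^\infty\|_\infty\le C(R\lambda)^{-1}\|\nabla v\|_\infty\le\tfrac12(\|v\|_\infty+\delta).$$
Since $v=v^\infty+\sum_Nv^N$, absorption gives $\|v^\infty\|_\infty\le C\delta\log\lambda$.

**Interpolation.** Let $s_N(z)=\big(\int|v^N[F_{\alpha+i\beta}](z)|^2d\beta\big)^{1/2}$, allowing $N=\infty$. By linearity and duality, $s_N(z)=\sup_{\|k\|_2\le1}|v^N[F_k](z)|$. Thus
$$\|s_N\|_\infty\le C\delta,\qquad\|s_\infty\|_\infty\le C\delta\log\lambda.$$
On the other hand, (8), (11) and Fubini give
$$\|s_N\|_2\le C\delta\lambda^{-n/4}N^{-1},\qquad\|s_\infty\|_2\le C\delta\lambda^{-n/4-1/2}.$$
So the norm to be estimated is at most
$$C\delta\lambda^{-n/(2t)}\Big(\sum_NN^{-2/t}+\lambda^{-1/t}\log\lambda\Big).\qquad∎$$

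In the next statement, $u_{\zeta_j}$ is constructed with the $j$th weight.

**Proposition 7.** There are a probability measure on quadruples $(\zeta_j)$ near $(\zeta_j^0)$ with $\zeta_j\cdot\zeta_j=0$ and $\sum_j\zeta_j=0$, and a function $K$ with $|K(y)|\le e^{-\kappa|y|^2}$ and $\int K\ne0$, both independent of $L$ and $\lambda$, such that
$$K_\lambda(y)=\mathbf 1_{\{|y|\le\sqrt\lambda/4\}}\ \mathbb E\prod_{j=1}^4u_{\zeta_j}(y/\sqrt\lambda)$$
satisfies $\|e^{\kappa|y|^2/4}(K_\lambda-K)\|_{L^s(\mathbb R^n)}\le C_s\delta$ for $1<s<\infty$.

*Proof.* The cone $\mathcal C=\{\zeta\ne0:\zeta\cdot\zeta=0\}$ has tangent space $\{\xi\in\mathbb C^n:\xi\cdot\zeta=0\}$. The tangent spaces at two linearly independent points span $\mathbb C^n$. Hence $\{(\zeta_j)\in\mathcal C^4:\sum\zeta_j=0\}$ is a manifold near $(\zeta_j^0)$, and its projections to $(\zeta_1,\zeta_2)\in\mathcal C^2$ and to $(\zeta_3,\zeta_4)\in\mathcal C^2$ are submersions.

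Choose a smooth probability density on this manifold, with small compact support near $(\zeta_j^0)$. Both pair marginals then have bounded densities. Cauchy–Schwarz gives, for any functions $H_j$,
$$\mathbb E\prod_j|H_j(\zeta_j)|\le C\prod_j\Big(\int_{\alpha\text{ near }\alpha_j^0}\int_{\Sigma_\alpha}|H_j(\alpha+i\beta)|^2d\beta\,d\alpha\Big)^{1/2}. \tag{12}$$

Put $K=\mathbb E\exp\sum_jB_{\zeta_j}$. Its pointwise bound follows from (2) and (7). A convergent complex Gaussian integral is nonzero and depends continuously on the quadratic form. So $\int K\ne0$ if the support of the density is small enough. Since $\sum\zeta_j=0$, we have $\mathbb E\prod_jU_{\zeta_j}(z)=K(\sqrt\lambda z)$.

On $|z|\le1/4$ write
$$u_{\zeta_j}=e^{\lambda\varphi_j}\big(e^{-\lambda\varphi_j}U_{\zeta_j}+v[F_{\zeta_j}]\big).$$
Here $\sum_j\varphi_j\le-\kappa|z|^2/4$ and $|e^{-\lambda\varphi_j}U_{\zeta_j}|\le e^{-\kappa\lambda|z|^2/4}$. Expand the product. To each term containing a remainder, apply (12), Hölder's inequality, Minkowski's inequality in $\alpha$, and Lemma 6 with $t=4s$. This gives
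$$\Big\|e^{\kappa\lambda|z|^2/4}\Big(\mathbb E\prod_ju_{\zeta_j}-K(\sqrt\lambda z)\Big)\Big\|_{L^s(|z|\le1/4)}\le C_s\delta\lambda^{-n/(2s)}.$$
Now rescale. The tail of $K$ on $|y|>\sqrt\lambda/4$ contributes $O(e^{-c\lambda})$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** It suffices to treat $1<s<\infty$. Let $q\in L^{s'}(M)$ annihilate all the products, and extend it by zero to $\widetilde M$. Let $D$ be the component of $\widetilde M^\circ\setminus\operatorname{supp}q$ containing $\mathcal O$. We must show that $D=\widetilde M^\circ$.

*Moving the sources.* We claim that
$$\int q\prod_{j=1}^4G\sigma_j\,dV=0\quad\text{for all bounded }\sigma_j\text{ with compact support in }D. \tag{13}$$
By Section 2, this holds for $\sigma_j\in C_c^\infty(\mathcal O)$. Fix such $\sigma_2,\sigma_3,\sigma_4$. The function $G(q\prod_{j\ge2}G\sigma_j)$ is harmonic in $D$ and vanishes in $\mathcal O$, so it vanishes in $D$. Thus $\sigma_1$ may be supported anywhere in $D$. Repeating the argument in the other three variables proves (13).

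*Inversion.* Suppose that $\bar x\in\partial D\cap\widetilde M^\circ$, and take a chart with $g(\bar x)=I$. Choose $x_1\in D$ close to $\bar x$, and let $R$ be its coordinate distance to the complement of $D$. The sphere of radius $R$ about $x_1$ meets $\operatorname{supp}q$. We obtain a contradiction by proving $q(x_0)=0$ at every $L^{s'}$-Lebesgue point $x_0$ with $0<|x_0-x_1|<3R/2$.

Use the coordinates $X=g(x_0)^{1/2}(x-x_1)$, rotated so that $X(x_0)=-dz_*$ with $d>0$. Put
$$z=z_*+dX/|X|^2.$$
Then $z(x_0)=0$ and $\varrho=d/|X|$. If $x_1$ is close enough to $\bar x$, the shell $A$ corresponds to a subset of the chart, and $\{\varrho\ge2\}$ corresponds to a subset of $D$.

We have $\partial X/\partial z=d\varrho^{-2}O(z)$, with $O(z)$ smooth and orthogonal. Let $\mathbf a=|g|^{1/2}g^{-1}$ in the $X$ coordinates. Then $\Delta_gu=0$ becomes $Lu=0$, with $L$ of the form (3) and
$$a(z)=O(z)^T\mathbf a(X(z))O(z),\qquad a(0)=I,\qquad\|a-I\|_{W^{1,\infty}(A)}\le Cd.$$
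So $\varepsilon$ is as small as we wish, uniformly in $x_0$, when $x_1$ is close to $\bar x$.

*Global solutions.* Choose $\chi_1\in C_c^\infty(\operatorname{int}A')$ equal to one on $\{3\rho\le\varrho\le5/2\}$. Regard $\chi_1u_{\zeta_j}$ as a function on $\widetilde M$. Then
$$-\Delta_g(\chi_1u_{\zeta_j})=\sigma_j+\sigma_j',$$
where $\sigma_j$ is supported in $\{5/2\le\varrho\le3\}\subset D$ and $\sigma_j'$ in $\{2\rho\le\varrho\le3\rho\}$. By (9) and Lemma 4(b), with constants now depending on $x_0$,
$$\|G\sigma_j'\|_\infty\le C\lambda^ne^{-20\lambda},\qquad\|\chi_1u_{\zeta_j}\|_\infty\le C\lambda^ne^{6\lambda}.$$
Since $G\sigma_j=\chi_1u_{\zeta_j}-G\sigma_j'$, we get
$$\prod_jG\sigma_j=\chi_1^4\prod_ju_{\zeta_j}+O(e^{-\lambda})\quad\text{uniformly on }\widetilde M.$$
By (9) and Lemma 4(c), the right side is exponentially small outside $\{|z|\le1/4\}$.

*Conclusion.* Write $q\,dV=\widetilde q(z)\,dz$. The Jacobian is positive and continuous, so $0$ is an $L^{s'}$-Lebesgue point of $\widetilde q$. Average (13) and multiply by $\lambda^{n/2}$. As $\lambda\to\infty$,
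$$0=\int\widetilde q(y/\sqrt\lambda)K_\lambda(y)\,dy+o(1)=\widetilde q(0)\int K_\lambda+o(1).$$
The second equality uses Hölder's inequality and the uniform $L^s$ bound on $e^{\kappa|y|^2/4}K_\lambda$. By Proposition 7, $|\int K_\lambda|\ge\frac12|\int K|>0$ for small $\varepsilon$ and large $\lambda$. Hence $q(x_0)=0$. ∎

**Proof of Corollary 2.** Suppose two nonlinearities with the same $\Lambda$ first differ in degree $k\ge3$. Their solutions with data $tf$ both equal $tu^f+O(t^3)$, and they differ by $O(t^k)$. The coefficient of $t^k$ in the difference of the two identities (1) gives
$$\int(q_k-\widetilde q_k)(u^f)^ku^{f'}dV=0.$$
Polarize in $f$, and take $k-3$ of the factors equal to one harmonic function that is positive in $M^\circ$. Theorem 1 gives $q_k=\widetilde q_k$, a contradiction. ∎

## 6. Proof of Theorem 3

### Step 1. Equality of all moments

The solution with data $tf$ is $tu_i^f+O(t^p)$ as $t\downarrow0$. By (1),
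$$\langle\Lambda_i(tf),f'\rangle=t\langle\Lambda_i^0f,f'\rangle+t^p\int q_i\mathcal N(u_i^f)u_i^{f'}dV_i+o(t^p).$$
So $\Lambda_1^0=\Lambda_2^0$, and $\int q_i\mathcal N(u_i^f)u_i^f\,dV_i$ is independent of $i$. By uniform approximation, the latter holds for every $f\in C_0(\Gamma)$, the continuous functions vanishing at infinity on $\Gamma$, extended by zero.

Fix a strictly positive $f_0\in C_0(\Gamma)$. The function $h_i=u_i^{f_0}$ is positive exactly on $X_i=M_i^\circ\cup\Gamma$. For real $f\in C_c(\Gamma)$ put
$$w_i^f=u_i^f/h_i,\qquad d\nu_i=q_ih_i^{p+1}dV_i.$$
The maximum principle gives $|w_i^f|\le\sup|f/f_0|$. Using the data $tf_0+f$, we see that
$$\int\mathcal N(t+w_i^f)(t+w_i^f)\,d\nu_i\quad\text{is independent of }i\text{ for all }t\in\mathbb R. \tag{14}$$

We claim that $\int(w_i^f)^kd\nu_i$ is independent of $i$ for every $k\ge0$. There are three cases.

*(i) $p$ is not an integer.* Expand $(t+w)^{p+1}$ for large $t$. No binomial coefficient vanishes, so (14) determines every moment.

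*(ii) $\mathcal N(t)=|t|^{p-1}t$ with $p$ even.* The distributional derivative $\partial_t^{p+2}|t+w|^{p+1}$ is a nonzero multiple of the point mass at $-w$. So (14) determines the distribution of $w_i^f$ under $\nu_i$.

*(iii) $\mathcal N(t)=t^p$ with an integer $p\ge8$.* This includes $|t|^{p-1}t$ for odd $p\ge9$. For a polynomial $P$ in finitely many of the variables $w^f$, let $P_i$ be the corresponding function on $X_i$. By (14) and polarization,
$$\int P_1\,d\nu_1=\int P_2\,d\nu_2\qquad\text{if }\deg P\le9. \tag{15}$$

The polynomials of degree at most four are dense in $L^2(\nu_i)$. Indeed, if $F$ is orthogonal to them, then $Fq_ih_i^{p-3}$ annihilates the products in Theorem 1. It lies in $L^2(dV_i)$ because $2p-6\ge p+1$, so $F=0$.

By (15) in degrees up to eight, the map $P_1\mapsto P_2$ on these polynomials is well defined and extends to a unitary operator $T:L^2(\nu_1)\to L^2(\nu_2)$ with $T1=1$. By (15) in degrees up to nine, $Tw_1^f=w_2^fT$ for the bounded multiplication operators $w_i^f$. Iterating gives $T\big((w_1^f)^k\big)=(w_2^f)^k$, and pairing with $1$ proves the claim.

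Choose real $f_1,f_2,\dots\in C_c^\infty(\Gamma)$ with $\{f_k/f_0\}$ dense in $C_0(\Gamma)$. Define
$$E_i=(w_i^{f_k})_{k\ge1},$$
a continuous map from $X_i$ into a compact product of intervals independent of $i$. By polarization, all mixed moments agree. The Stone–Weierstrass theorem therefore gives
$$(E_1)_*\nu_1=(E_2)_*\nu_2. \tag{16}$$
Since $q_i>0$ almost everywhere, taking supports gives $\overline{E_1(X_1)}=\overline{E_2(X_2)}$.

### Step 2. Each $E_i$ is a topological embedding

Drop the index $i$. Suppose that $y_k,y\in X$ and $E(y_k)\to E(y)$, but $y_k\to y'\ne y$ in $M$. Then $w^f(y_k)\to w^f(y)$ for every $f\in C_c(\Gamma)$. Choose the extension in Section 2 with $y\in\widetilde M^\circ$. We obtain
$$G(y_k,\cdot)/h(y_k)\longrightarrow G(y,\cdot)/h(y)\quad\text{in }\mathcal D'(\mathcal O).$$

The functions on the left are nonnegative and harmonic away from $y_k$. By Harnack's inequality, a subsequence converges to a harmonic function on $\widetilde M^\circ\setminus\{y'\}$. By unique continuation, the limit equals $G(y,\cdot)/h(y)$ away from $y$ and $y'$. This is impossible, because $G(y,\cdot)$ is unbounded near $y$. So $E$ is injective and has a continuous inverse on its image.

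Each $E_i(X_i)$ is therefore locally compact, hence open in the common closure. Thus
$$\Omega_i=E_i^{-1}\big(E_1(X_1)\cap E_2(X_2)\big)$$
is open in $X_i$, and $\Phi=E_2^{-1}E_1:\Omega_1\to\Omega_2$ is a homeomorphism. It satisfies $w_2^f\circ\Phi=w_1^f$ for all $f\in C_c(\Gamma)$.

Since $w_i^f=f/f_0$ on $\Gamma$, we have $\Gamma\subset\Omega_i$ and $\Phi|_\Gamma=\mathrm{id}$. In particular, $\Phi$ maps interior points to interior points.

### Step 3. The map $\Phi$ is conformal

Put $\gamma_i=h_i^2|g_i|^{1/2}g_i^{-1}$, which is locally Lipschitz in the interior. A function $w$ solves $\operatorname{div}(\gamma_i\nabla w)=0$ exactly when $h_iw$ is harmonic. We use two standard facts.

*Runge approximation.* A solution near the closure of a small interior coordinate ball $B$ is a limit in $C^1_{\rm loc}(B)$ of functions $w_i^f$. To see this, let $F\in L^2(B)$ be orthogonal to $G\sigma$ for all $\sigma\in C_c^\infty(\mathcal O)$. Then $GF$ vanishes in $\mathcal O$, and hence outside $\overline B$. By Green's formula, $F$ is orthogonal to every function harmonic near $\overline B$. This gives approximation in $L^2(B)$, and interior estimates give the assertion.

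*Blow-up.* Suppose a polynomial $P$ solves the equation with constant coefficients $\gamma_i(x)$. Solve the equation with coefficients $\gamma_i(x+\tau y)$ on $|y|<2$, with boundary values $P$. By the $W^{2,t}$ estimates, the solutions converge to $P$ in $C^1(|y|\le1)$ as $\tau\to0$.

Taking $P$ linear shows that, near each interior point, $n$ of the functions $w_i^f$ form a $W^{2,t}$ chart. Since $w_2^f\circ\Phi=w_1^f$, both $\Phi$ and $\Phi^{-1}$ are $C^1$ in the interior. Such charts therefore correspond under $\Phi$, and $\Phi\in W^{2,t}_{\rm loc}$.

Let
$$\widetilde\gamma=|\det D\Phi|\,D\Phi^{-1}(\gamma_2\circ\Phi)D\Phi^{-T}\in W^{1,t}_{\rm loc}.$$
Every $w_1^f$ solves $\operatorname{div}(\widetilde\gamma\nabla w)=0$ in $\Omega_1\cap M_1^\circ$. By Runge approximation, so does every local solution of the $\gamma_1$ equation.

Blow-up with quadratic $P$ now shows that $\operatorname{tr}(\gamma_1(x)H)=0$ implies $\operatorname{tr}(\widetilde\gamma(x)H)=0$ for symmetric $H$. Hence $\widetilde\gamma=\mu\gamma_1$ with $0<\mu\in W^{1,t}_{\rm loc}$. Comparing the two equations gives $\gamma_1\nabla\mu\cdot\nabla w_1^f=0$ for every $f$. So $\mu$ is locally constant.

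Put $b=h_1/(h_2\circ\Phi)$. This function is positive and continuous on $\Omega_1$, and equals one on $\Gamma$. It is $g_1$-harmonic in the interior, because $1/h_2$ solves the $\gamma_2$ equation. We have shown that
$$u_2^f\circ\Phi=u_1^f/b,\qquad\Phi^*g_2=(\mu b^2)^{2/(n-2)}g_1. \tag{17}$$

### Step 4. The map $\Phi$ is a global isometry

Take a small half-ball $V\subset\Omega_1$ centred on $\Gamma$ and containing its flat face. On its interior $\mu$ is constant. By boundary regularity, $b$ is $W^{2,t}$ up to $V\cap\Gamma$.

Let $f\in C_c^\infty(\Gamma)$ and $u=u_1^f$, and let $v\in C_c^\infty(V)$ have trace $f'$. By (17), $(v/b)\circ\Phi^{-1}$ is a continuous $H^1$ function on $M_2$ with trace $f'$. Use it as the test function for $\Lambda_2^0f$, together with the identity
$$b^2\langle\nabla(u/b),\nabla(v/b)\rangle=\langle\nabla u,\nabla v\rangle-\langle\nabla b,\nabla(uv/b)\rangle. \tag{18}$$
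Since $b$ is harmonic, this yields
$$\langle\Lambda_2^0f,f'\rangle=\mu\langle\Lambda_1^0f,f'\rangle-\mu\int_\Gamma(\partial_\nu b)ff'\,dS_1.$$
As $\Lambda_1^0=\Lambda_2^0$, it follows that
$$(\mu-1)\partial_\nu u_1^f=\mu f\,\partial_\nu b\quad\text{on }V\cap\Gamma.$$

Choose $f\ne0$ vanishing on an open subset of $V\cap\Gamma$. By unique continuation, $\partial_\nu u_1^f$ does not vanish identically on that subset, so $\mu=1$. Varying $f$ now gives $\partial_\nu b=0$ on $V\cap\Gamma$. By unique continuation, $b=\mu=1$ on the component $\Omega^0$ of $\Omega_1\cap M_1^\circ$ that contains the interior of $V$.

This component is closed in $M_1^\circ$. Indeed, let $x_k\in\Omega^0$ converge to $x\in M_1^\circ$, and pass to a subsequence with $\Phi(x_k)\to y\in M_2$. Since $b=1$, we have $h_2(y)=h_1(x)>0$. Hence $y\in X_2$ and $E_2(y)=E_1(x)$, so $x\in\Omega^0$.

Thus $\Omega^0=M_1^\circ$ and $\Omega_1=X_1$. By symmetry, $\Omega_2=X_2$. By (17), $\Phi$ is an isometry of the interiors, and it extends to their metric completions $M_1$ and $M_2$. Finally, (16) and $h_2\circ\Phi=h_1$ give $q_2\circ\Phi=q_1$ almost everywhere. ∎

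## 7. Sharpness of the Lipschitz hypothesis

We adapt the conformal construction of Daudé, Kamran and Nicoleau [DKN]. Mandache [M] constructed a symmetric uniformly elliptic matrix $\mathbf a$ on $\mathbb R^3$, Hölder continuous of every order less than one, and a nonzero solution of $\operatorname{div}(\mathbf a\nabla w)=0$ vanishing in a half-space. Extend this example to $\mathbb R^n$ by a product.

Let $M$ be a closed ball on which $w\not\equiv0$, with a boundary patch $\Gamma$ inside the open half-space. Define $g$ by $|g|^{1/2}g^{-1}=\mathbf a$. For small $\tau$ put
$$b_\tau=1+\tau w,\qquad g_\tau=b_\tau^{4/(n-2)}g,\qquad q_\tau=b_\tau^{\,p-(n+2)/(n-2)}.$$

By (18), the map $u\mapsto u/b_\tau$ takes solutions for $(g,1)$ to solutions for $(g_\tau,q_\tau)$. Since $b_\tau=1$ near $\Gamma$, all these pairs have the same local Dirichlet-to-Neumann map. But the volume $\int b_\tau^{2n/(n-2)}dV_g$ is strictly convex in $\tau$, so the metrics $g_\tau$ are not all isometric. Hence Theorem 3 fails in every class $C^{0,\vartheta}$ with $\vartheta<1$.
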